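\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Embedded surfaces and their half--densities]{Embedded surfaces are determined by their mean curvature half--density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conformal immersion into 3--space carries a Dirac equation whose potential is the mean curvature half--density. This equation governs the Bonnet problem and the closing of Christoffel and Darboux transforms. We show that on a compact embedded surface the periods of its solutions obey a strict inequality of the type of Riemann's bilinear relations, so that all global solutions are constant. We also prove that compact embedded surfaces of any genus are determined, up to similarity, by their conformal structure and mean curvature half--density. An embedded torus has no Bonnet mate, not even an immersed one, and a compact embedded isothermic surface has neither a closed Christoffel dual nor a Darboux transform with trivial multiplier.
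\end{abstract}

\maketitle

\section{Introduction}

In 1867 Bonnet \cite{Bonnet} asked whether a surface in 3--space can be recovered from its metric and its mean curvature $H$. Two non--congruent immersions which share these data are called \emph{Bonnet mates}, and Bianchi \cite{Bianchi} traced them back to isothermic surfaces. Lawson and Tribuzy \cite{LT} proved that spheres have no mates, and that a compact surface with non--constant $H$ has at most one. Compact examples were finally found by Bobenko, Hoffmann and Sageman-Furnas \cite{BHS}. They are tori with self--intersections.

Kamberov, Pedit and Pinkall \cite{KPP} placed the problem in conformal geometry. Here the metric is discarded, and one keeps only the conformal structure and the \emph{mean curvature half--density} $H|df|$ of the immersion $f: M\to\R^3=\Im\H$. Immersions with the same data arise from quaternionic solutions of the Dirac equation
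\begin{equation}\label{eq:dirac}
df\wedge d\beta=0\,.
\end{equation}
Whether $H|df|$ determines $f$ is thus a basic question of quaternionic surface theory \cite{Kamberov,PP}, and of its use in geometry processing \cite{CPS}. In general the answer is no, even in genus zero, as the Dirac spheres show \cite{Richter,BP}.

The same equation underlies the transformations of isothermic surfaces. A Christoffel dual solves \eqref{eq:dirac}, and so does one component of each parallel section of the associated family. Cho, Leschke and Ogata \cite{CLO} obtain two--step Darboux transforms by differentiating these sections in the spectral parameter, and study their closing through the multipliers of the sections.

In this paper we show that embeddedness rules out all non--constant global solutions of \eqref{eq:dirac}, and that it restores uniqueness in the conformal Bonnet problem. No assumption is made on the genus or on the sign of $H$.

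After fixing notation in Section~\ref{sec:background}, we prove a period inequality in Section~\ref{sec:periods}. If $f$ is a compact embedded surface of genus $g$ and $\omega\ne0$ is a closed 1--form with $df\wedge\omega=0$, then
\[
\sum_{n=1}^g\Re\Big(\overline{\textstyle\int_{a_n}\omega}\ {\textstyle\int_{b_n}f\omega}+\overline{\textstyle\int_{b_n}\omega}\ {\textstyle\int_{a_n}f\omega}\Big)>0\,,
\]
where the cycles $a_n$ bound outside the surface and the cycles $b_n$ inside (Theorem~\ref{thm:period}). In particular $\omega$ is never exact. If $f$ is isothermic, it follows that its Christoffel dual does not close, that no Darboux transform has trivial multiplier, and that no Darboux transform in the 3--sphere closes for small spectral parameter (Theorem~\ref{thm:closing}).

Section~\ref{sec:uniqueness} contains the uniqueness results. A compact embedded surface is determined up to similarity by its conformal structure and half--density among all \emph{immersions} with the same spin structure (Theorem~\ref{thm:one}). For Bonnet mates of tori, a derivative in the spectral parameter removes the condition on the spin structure: \emph{an embedded torus has no Bonnet mate} (Theorem~\ref{thm:torus}). If both surfaces are embedded, the condition can be removed in every genus, and an inequality suffices: \emph{two conformal embeddings with $H|df|\ge\tilde H|d\tilde f|$ differ by a similarity} (Theorem~\ref{thm:two}). For spheres these data are free parameters: the half--density modulo constants is a global chart on the space of conformal embeddings modulo similarities (Corollary~\ref{cor:chart}). We close with examples in Section~\ref{sec:examples}.

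The closest earlier result known to us is due to Hijazi and Montiel \cite{HM}. Their eigenvalue estimate implies that \eqref{eq:dirac} has only constant solutions if $f$ is embedded \emph{and $H>0$}, and it gives the corresponding case of Theorem~\ref{thm:one}. Like \cite{Reilly,HMZ}, it uses an integral identity on the enclosed domain. We use this identity, which is the flat case of the one in Witten's proof of the positive mass theorem \cite{Witten}, on both sides of the surface at once, so that the boundary terms cancel. Gluing an interior to an exterior region, as we do for Theorem~\ref{thm:two}, is the idea behind the positive mass theorem with corners \cite{Miao,ST}, where the gluing is isometric. We observe that a conformal gluing is enough.

One case of the Bonnet problem for embedded surfaces is not settled here. For $g\ge2$ we do not exclude a mate which has self--intersections and induces a different spin structure.

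\section{Background}\label{sec:background}

Throughout, $M$ is a compact connected Riemann surface of genus $g$, and immersions and forms are smooth. We follow the conventions of \cite{CLO}, except that the unit sphere with outward normal has $H=1$.

\subsection{Conformal immersions and spin transformations}

We write $\R^3=\Im\H$ with basis $(e_1,e_2,e_3)=(i,j,k)$. A conformal immersion $f:M\to\R^3$ with Gauss map $N$ and area form $dA$ satisfies
\[
*df=N\,df=-df\,N\,,\qquad df\wedge df=2N\,dA\,,\qquad df\wedge dN=2HN\,dA\,.
\]
For $\H$--valued 1--forms we have $\overline{\theta\wedge\theta'}=-\bar\theta'\wedge\bar\theta$. Since $\bar f=-f$, the real bilinear form
\begin{equation}\label{eq:B}
B(\theta,\theta')=\int_M\Re(\bar\theta\wedge f\theta')
\end{equation}
is symmetric.

\begin{definition}
An $\H$--valued 1--form $\omega$ is \emph{holomorphic} with respect to $f$ if $d\omega=0$ and $df\wedge\omega=0$. A function $\beta$ is holomorphic if $d\beta$ is.
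\end{definition}

If $\omega$ is holomorphic then $f\omega$ is closed. Holomorphic functions form the kernel of the operator $T$ given by $T\beta\,dA=-df\wedge d\beta$. It is elliptic and right $\H$--linear. It is also formally self--adjoint, because $\int_M\Re(\bar\phi\,T\beta)\,dA=B(d\phi,d\beta)$ by Stokes' theorem.

Let $\tilde f:M\to\R^3$ be a second conformal immersion. Then
\[
d\tilde f=\bar\sigma\,df\,\sigma\,,\qquad \tilde N=\sigma^{-1}N\sigma\,,\qquad |d\tilde f|=|\sigma|^2|df|\,,
\]
where $\sigma$ has values in $\H\setminus\{0\}$ and is unique up to sign. Globally, $\sigma$ is a section of $F\otimes\H$ for a flat real line bundle $F$ with holonomy in $\{\pm1\}$. The two immersions \emph{induce the same spin structure} if $F$ is trivial. This holds if $g=0$, and also if they are regularly homotopic. If $\sigma$ is locally constant, then $\tilde f$ differs from $f$ by an orientation preserving similarity.

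\begin{lemma}[\cite{KPP}]\label{lem:spin}
The 2--form $\kappa=\bar\sigma\,df\wedge d\sigma$ is real, and
\[
\kappa=|\sigma|^2\big(H-|\sigma|^2\tilde H\big)\,dA\,.
\]
In particular, $\sigma$ is holomorphic if and only if $H|df|=\tilde H|d\tilde f|$.
\end{lemma}

\begin{proof}
For any $\sigma$ we have $d(\bar\sigma\,df\,\sigma)=\bar\kappa-\kappa$, so $\kappa$ is real exactly when $\bar\sigma\,df\,\sigma$ is closed. Differentiating $\tilde N=\sigma^{-1}N\sigma$ gives
\begin{align*}
d\tilde f\wedge d\tilde N&=\bar\sigma\,df\wedge dN\,\sigma+\bar\sigma\,df\,N\wedge d\sigma-\kappa\tilde N\\
&=2\big(|\sigma|^2H\,dA-\kappa\big)\tilde N\,,
\end{align*}
where we used $df\,N=-N\,df$ and $\bar\sigma N=\tilde N\bar\sigma$. The left hand side equals $2\tilde H\tilde N|\sigma|^4dA$.
\end{proof}

\subsection{Isothermic surfaces and Darboux transforms}

As in \cite{CLO}, we call $f$ \emph{isothermic} if there is a holomorphic 1--form $\omega\not\equiv0$ on $M$ with $\omega\wedge df=0$. A primitive of $\omega$ is a \emph{Christoffel dual} of $f$. The \emph{associated family} consists of the flat connections
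\[
d_\lambda=d+\lambda\eta\,,\qquad \eta=\begin{pmatrix}f\omega&-f\omega f\\ \omega&-\omega f\end{pmatrix},\qquad\lambda\in\R\,,
\]
on $M\times\H^2$. A section $\varphi=\binom10\alpha+\binom f1\beta$ is $d_\varrho$--parallel if and only if
\begin{equation}\label{eq:parallel}
d\alpha=-df\,\beta\,,\qquad d\beta=-\varrho\,\omega\,\alpha\,.
\end{equation}
For $\varrho\neq0$, a non--zero parallel section on the universal cover gives a \emph{Darboux transform} $\varphi\H$ with values in $\H\mathrm{P}^1=S^4$. We allow it to be singular, that is, to meet $f$. It is \emph{closed} if it is defined on $M$. This happens when $\gamma^*\varphi=\varphi h_\gamma$ for all $\gamma\in\pi_1(M)$, and $h$ is then called the \emph{multiplier}. These formulae also hold for $\H$--valued $f$, and a M\"obius transformation conjugates $\eta$ by a constant matrix.

\section{Periods of embedded surfaces}\label{sec:periods}

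In this section $f:M\to\R^3$ is a conformal embedding. Let $\Omega_+$ and $\Omega_-$ be the closures of the bounded and the unbounded component of $\R^3\setminus f(M)$. Holomorphicity does not depend on the orientation of $M$, so we may assume that $N$ points into $\Omega_-$.

\subsection{The period inequality}

By the Mayer--Vietoris sequence, $H_1(M,\R)$ is the direct sum of the kernels of the maps to $H_1(\Omega_\pm,\R)$. Both kernels are isotropic for the intersection form. Hence there is a symplectic basis $a_1,\dots,a_g,b_1,\dots,b_g$, with $a_m\cdot b_n=\delta_{mn}$, such that the $a_n$ bound in $\Omega_-$ and the $b_n$ bound in $\Omega_+$. For a holomorphic 1--form $\omega$ we put
\[
\E(\omega)=\sum_{n=1}^g\Re\Big(\overline{\textstyle\int_{a_n}\omega}\ {\textstyle\int_{b_n}f\omega}+\overline{\textstyle\int_{b_n}\omega}\ {\textstyle\int_{a_n}f\omega}\Big)\,.
\]
We will identify this number with an energy. Write $x=\sum x_pe_p$ for the position vector of $\R^3$, and $\D=\sum e_p\partial_p$ for the Dirac operator, so that $\D^2=-\Delta$.

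\begin{lemma}\label{lem:algebra}
Let $\Theta=\sum\Theta_p\,dx_p$ be an $\H$--valued 1--form on a domain in $\R^3$, and let $|\Theta|^2=\sum|\Theta_p|^2$. Then
\[
\bar\Theta\wedge dx\wedge\Theta=\Big(\big|\textstyle\sum_p e_p\Theta_p\big|^2-|\Theta|^2\Big)\vol\,.
\]
\end{lemma}

\begin{proof}
The left hand side is $\sum\epsilon_{pqr}\bar\Theta_pe_q\Theta_r\,\vol$. Now expand $|\sum e_p\Theta_p|^2$ using $\bar e_pe_r=\delta_{pr}+\sum_q\epsilon_{pqr}e_q$.
\end{proof}

\begin{theorem}[Period inequality]\label{thm:period}
Let $f:M\to\R^3$ be a conformal embedding of a compact Riemann surface. Then $\E(\omega)>0$ for every holomorphic 1--form $\omega\not\equiv0$.
\end{theorem}

\begin{proof}
We regard $\omega$ as a surface current and consider its Biot--Savart field. Write $f=\sum f_pe_p$, and define single layer potentials
\[
A_p(x)=\frac1{4\pi}\int_M\frac{df_p\wedge\omega}{|x-f|}\,,\qquad p=1,2,3\,.
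\]
They are continuous on $\R^3$, harmonic off $f(M)$, and smooth up to the boundary on each of $\Omega_\pm$. The inner minus the outer limit of $\partial_NA_p$ is the density $J_p$ given by $J_p\,dA=df_p\wedge\omega$; see \cite[Ch.~7, \S11]{Taylor}. Put
\[
\Theta=\sum_p(\curl A)_p\,dx_p\,,
\]
and let $\Theta_\pm$ be the pull--backs to $M$ of its boundary values from $\Omega_\pm$. Note that $\Theta=O(|x|^{-2})$ at infinity. We need three further properties.

First, $\Theta$ is closed on $\Omega_\pm$. Indeed, since $d\omega=0$, Stokes' theorem gives
\[
\diver A=-\frac1{4\pi}\int_M d\Big(\frac1{|x-f|}\Big)\wedge\omega=0
\]
off $f(M)$, and so $\curl\curl A=\nabla\diver A-\Delta A=0$.

Second, $df\wedge\omega=0$ implies $\sum e_pA_p=0$. Applying $\D$ yields
\[
0=-\diver A+\sum_pe_p\Theta_p=\sum_pe_p\Theta_p\,.
\]

Third, we have
\begin{equation}\label{eq:jump}
\Theta_+-\Theta_-=\omega\,.
\end{equation}
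It is enough to check this for each real component of $\omega$. If $V$ is the tangent vector field dual to that component, the corresponding density is $J=V\times N$. The tangential derivatives of $A$ do not jump, so $\curl A$ jumps by $N\times J=V$.

The first two properties and Lemma~\ref{lem:algebra} give
\[
d(\bar\Theta\wedge x\Theta)=-\bar\Theta\wedge dx\wedge\Theta=|\Theta|^2\,\vol\,.
\]
We integrate over $\Omega_+$ and $\Omega_-$. The sphere $|x|=R$ contributes $O(R^{-1})$. By the symmetry of \eqref{eq:B} and by \eqref{eq:jump},
\[
\int_{\R^3}|\Theta|^2=B(\Theta_+,\Theta_+)-B(\Theta_-,\Theta_-)=\int_M\Re\big(\overline{(\Theta_++\Theta_-)}\wedge f\omega\big)\,.
\]
Both $\Theta_++\Theta_-$ and $f\omega$ are closed, so we can evaluate the last integral by the classical formula
\[
\int_M\theta\wedge\theta'=\sum_{n=1}^g\Big(\int_{a_n}\theta\int_{b_n}\theta'-\int_{b_n}\theta\int_{a_n}\theta'\Big)\,.
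\]
The $b$--periods of $\Theta_+$ and the $a$--periods of $\Theta_-$ vanish. By \eqref{eq:jump}, the form $\Theta_++\Theta_-$ therefore has the $a$--periods of $\omega$ and the $b$--periods of $-\omega$. Thus
\[
\E(\omega)=\int_{\R^3}|\Theta|^2\,.
\]
If this vanishes, then $\omega=0$ by \eqref{eq:jump}.
\end{proof}

\begin{cor}\label{cor:vanishing}
Let $f:M\to\R^3$ be a conformal embedding and $\omega$ a holomorphic 1--form. If $\omega$ is exact, or if $(f-x_0)\omega$ is exact for some $x_0\in\R^3$, then $\omega=0$. In particular, every holomorphic function on $M$ is constant.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:period} to $f$ or to $f-x_0$, respectively.
\end{proof}

\begin{cor}
On a compact embedded surface, every class in $H^1(M,\H)$ contains exactly one holomorphic 1--form.
\end{cor}

\begin{proof}
Uniqueness is Corollary~\ref{cor:vanishing}. If $\theta$ is closed, then $\theta+d\beta$ is holomorphic exactly when $T\beta\,dA=df\wedge\theta$. This equation is solvable, since $T$ is elliptic and self--adjoint with kernel $\H$, and $\int_Mdf\wedge\theta=0$.
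\end{proof}

\begin{rem}
If $H$ is constant, then $N-Hf$ is a holomorphic function. So Corollary~\ref{cor:vanishing} contains Alexandrov's theorem \cite{Alexandrov} that a compact embedded surface of constant mean curvature is a round sphere.
\end{rem}

\subsection{Closing conditions}

We now apply the period inequality to the transforms of an isothermic surface.

\begin{theorem}\label{thm:closing}
Let $f:M\to\R^3$ be a compact embedded isothermic surface.
\begin{enumerate}
\item The Christoffel dual of $f$ is not defined on $M$.
\item For $\varrho\neq0$ there is no non--zero $d_\varrho$--parallel section with trivial multiplier.
\item There is $\varrho_0>0$ such that for $0<|\varrho|<\varrho_0$ no Darboux transform of $f$ with parameter $\varrho$ and values in $S^3=\R^3\cup\{\infty\}$ is closed.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The form $\omega$ is not exact by Corollary~\ref{cor:vanishing}.

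(2) Let $\alpha,\beta$ solve \eqref{eq:parallel} on $M$. Then $\beta$ is holomorphic, hence constant. It follows that $\omega\alpha=0$ and that $\alpha+f\beta$ is constant. Unless $\alpha=\beta=0$, the function $\alpha$ then has at most one zero, and so $\omega\equiv0$, a contradiction.

(3) Suppose that there are such closed transforms with parameters $\varrho_n\to0$. Their values at a base point are lines $\ell_n\in S^3$ which are invariant under the holonomies
\[
\mathcal M_\gamma(\varrho_n)=1-\varrho_n\int_\gamma\eta+O(\varrho_n^2)\,.
\]
A subsequence converges to a line $v\H\in S^3$. Since $\ell_n$ is invariant under $(\mathcal M_\gamma(\varrho_n)-1)/\varrho_n$, the limit is invariant under all periods $\int_\gamma\eta$. Now
\[
\eta v=\binom{f\omega_v}{\omega_v}\,,\qquad \omega_v=\omega\,(v_1-fv_2)\,,
\]
and $\omega_v$ is holomorphic because $\omega\wedge df=0$. If $v=\binom10$, invariance says that $\omega_v$ is exact. If $v=\binom{x_0}1$ with $x_0\in\R^3$, it says that $(f-x_0)\omega_v$ is exact. In both cases $\omega_v=0$ by Corollary~\ref{cor:vanishing}. As $v_1-fv_2$ has at most one zero, we again obtain $\omega\equiv0$.
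\end{proof}

\section{Uniqueness of embedded surfaces}\label{sec:uniqueness}

\subsection{One embedded surface}

Here only the first of the two surfaces is assumed to be embedded.

\begin{theorem}\label{thm:one}
Let $f:M\to\R^3$ be a conformal embedding, and let $\tilde f:M\to\R^3$ be a conformal immersion which induces the same spin structure. If $\tilde H|d\tilde f|=H|df|$, then $\tilde f$ differs from $f$ by a similarity. In particular, $f$ is not regularly homotopic to a Bonnet mate.
\end{theorem}

\begin{proof}
The spin transformation $\sigma$ is a function on $M$. It is holomorphic by Lemma~\ref{lem:spin}, and so it is constant by Corollary~\ref{cor:vanishing}. If the metrics agree then $|\sigma|=1$, and the similarity is a rigid motion.
\end{proof}

If the spin structures differ, then $\sigma$ has multiplier $\pm1$ and Corollary~\ref{cor:vanishing} does not apply to it. For Bonnet mates of tori we can produce a single--valued holomorphic function from $\sigma$.

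\begin{theorem}\label{thm:torus}
An embedded torus in $\R^3$ has no Bonnet mate. Thus both surfaces in any Bonnet pair of tori have self--intersections.
\end{theorem}

\begin{proof}
Let $f$ be an embedded torus, and let $\tilde f$ be an immersion with the same metric and mean curvature. Then $d\tilde f=\bar\sigma\,df\,\sigma$, where $\sigma$ is a section of $F\otimes\H$ with $|\sigma|=1$ and $df\wedge d\sigma=0$. By Theorem~\ref{thm:one} it suffices to show that $F$ is trivial.

Suppose it is not. Then $H^0(M,F)=0$, and $H^2(M,F)=0$ by Poincar\'e duality. Since the Euler characteristic of $M$ is zero, also $H^1(M,F)=0$. The $F\otimes\H$--valued form $\bar\sigma\,df$ is closed, because
\[
d(\bar\sigma\,df)=d\bar\sigma\wedge df=\overline{df\wedge d\sigma}=0\,.
\]
Hence $\bar\sigma\,df=dm$ for a section $m$ of $F\otimes\H$. As $F\otimes F$ is canonically trivial,
\[
\beta=\sigma m-f
\]
is a function on $M$. Using $\sigma\bar\sigma=1$ we find
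\[
d\beta=d\sigma\,m+\sigma\bar\sigma\,df-df=d\sigma\,m\,.
\]
Thus $\beta$ is holomorphic, and Corollary~\ref{cor:vanishing} gives $d\sigma\,m=0$. The zeros of $m$ are isolated since $dm$ is injective, so $d\sigma=0$. This contradicts $H^0(M,F)=0$.
\end{proof}

\begin{rem}
Locally, $\sigma$ is the isothermic surface in $S^3$ which belongs to the Bonnet pair \cite{Bianchi,KPP}, and $m$ is its Christoffel dual. Consider the system \eqref{eq:parallel} for this surface and its solution $(1,0)$ at $\varrho=0$. The pair $(\sigma m-f,-m)$ solves the system obtained by differentiating with respect to $\varrho$ at this solution. So we have used the Sym--type construction of \cite{CLO}, at the parameter zero. In any genus, the proof shows that a mate of an embedded surface must have $[\bar\sigma\,df]\neq0$ in $H^1(M,F\otimes\H)$.
\end{rem}

\subsection{Two embedded surfaces}

If both surfaces are embedded, we can glue the inside of one to the outside of the other.

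\begin{theorem}[Comparison of half--densities]\label{thm:two}
Let $f,\tilde f:M\to\R^3$ be conformal embeddings of a compact Riemann surface, with outward pointing Gauss maps. If
\[
H|df|\ \ge\ \tilde H|d\tilde f|
\]
everywhere on $M$, then $\tilde f$ differs from $f$ by an orientation preserving similarity.
\end{theorem}

The condition on the Gauss maps can always be arranged by composing with a reflection. Hence a compact embedded surface is determined up to similarity, among embedded surfaces, by its conformal structure and the half--density of its outward normal.

Let $\Omega$ be the closed region inside $f(M)$, and let $\tilde\Omega$ be the closed region outside $\tilde f(M)$. We identify both boundaries with $M$, and write $d\tilde f=\bar\sigma\,df\,\sigma$. The proof rests on the following existence statement, which does not involve the mean curvatures.

\begin{lemma}\label{lem:transmission}
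There are flat real line bundles $E$ over $\Omega$ and $\tilde E$ over $\tilde\Omega$, with holonomy in $\{\pm1\}$ and $E\otimes\tilde E\cong F$ over $M$, and sections $\Psi$ of $E\otimes\H$ and $\Phi$ of $\tilde E\otimes\H$ with the following properties. They are not both zero, they are of class $W^{1,2}$ on bounded sets, and
\[
\D\Psi=0\,,\qquad\D\Phi=0\,,\qquad\Psi=\sigma\Phi\ \text{ on }M\,.
\]
Moreover, $\Phi$ is bounded and $d\Phi=O(|x|^{-3})$ at infinity.
\end{lemma}

\begin{proof}
\emph{The glued manifold.} Let $X=\Omega\cup_M\tilde\Omega\cup\{\infty\}$. We make $X$ a closed smooth 3--manifold by using the chart $x\mapsto x^{-1}$ at $\infty$ and the collar
\[
(p,t)\mapsto\begin{cases}f(p)+tN(p)\,,&t\le0\,,\\ \tilde f(p)+t|\sigma(p)|^2\tilde N(p)\,,&t\ge0\,.\end{cases}
\]
Along $M$, a vector $y\in\R^3$ on the side of $\Omega$ is then identified with $\bar\sigma y\sigma$ on the side of $\tilde\Omega$. In particular $X$ is oriented. Choose smooth positive functions $u,v$ on $\tilde\Omega$ with
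\[
u=|\sigma|^{-2},\quad v=|\sigma|^{-1}\ \text{ on }M\,,\qquad u=v=|x|^{-2}\ \text{ for large }|x|\,.
\]
The metric $\mathsf g$ given by $|dx|^2$ on $\Omega$ and by $u^2|dx|^2$ on $\tilde\Omega$ is continuous on $X$. It is smooth on either side of $M$, including at $\infty$, and so it is Lipschitz.

\emph{The spinor bundle.} Every oriented 3--manifold has a spin structure \cite[Ch.~II, \S2]{LM}. Fix one on $X$, and let $\Sigma$ be the spinor bundle of $\mathsf g$, with fibre $\H$. The Euclidean frames of $\Omega$ and $\tilde\Omega$ lift to spin frames up to sign. They therefore give identifications
\[
\Sigma|_\Omega=E\otimes\H\,,\qquad\Sigma|_{\tilde\Omega}=\tilde E\otimes\H
\]
with flat real line bundles $E,\tilde E$, under which Clifford multiplication is left multiplication. Along $M$ the two orthonormal frames differ by conjugation with $\sigma$. Hence $E\otimes\tilde E\cong F$ over $M$, and the components $\xi_+$ and $\xi_-$ of a spinor $\xi$ in the two frames satisfy $\xi_+=|\sigma|^{-1}\sigma\xi_-$. Thus every $\xi\in W^{1,2}(X,\Sigma)$ gives a pair
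\begin{equation}\label{eq:pair}
\Psi=\xi_+\,,\qquad\Phi=v\xi_-\,,\qquad\text{with }\Psi=\sigma\Phi\text{ on }M\,.
\end{equation}

\emph{The operator.} Define $P:W^{1,2}(X,\Sigma)\to L^2(X,\Sigma)$ by
\[
P\xi=\D\xi_+\ \text{ on }\Omega\,,\qquad P\xi=(uv)^{-1}\D(v\xi_-)\ \text{ on }\tilde\Omega\,.
\]
By conformal covariance, the Dirac operator of $\mathsf g$ is $u^{-2}\D u$ on $\tilde\Omega$. So $P$ agrees with this Dirac operator near $\infty$, and differs from it elsewhere by a bounded term of order zero.

We claim that $P$ is Fredholm of index zero. A first order elliptic operator on a closed manifold, with continuous leading coefficients and bounded lower order coefficients, satisfies the elliptic estimate. It is therefore semi--Fredholm from $W^{1,2}$ to $L^2$. The index of semi--Fredholm operators is constant along norm continuous paths and is unchanged by compact perturbations \cite[Ch.~IV, \S5]{Kato}, such as bounded terms of order zero. Join $\mathsf g$ linearly to a smooth metric, and identify the orthonormal frames along the path by positive square roots. Modulo compact operators, this joins $P$ to the Dirac operator of a smooth metric, which is self--adjoint. The claim follows.

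\emph{The solution.} If $\ker P\ne0$, take $\xi\neq0$ in the kernel and define $\Psi,\Phi$ by \eqref{eq:pair}. Otherwise $P$ is onto. The bundle $\tilde E$ is trivial outside a large ball. Let $\chi$ be a smooth function supported there, with $\chi=1$ near infinity. Solve $P\xi=-(uv)^{-1}\D\chi$, and put $\Psi=\xi_+$ and $\Phi=v\xi_-+\chi$.

In both cases the equations of the lemma hold, and $\xi$ is smooth near $\infty$ by elliptic regularity. Hence $\Phi=c+O(|x|^{-2})$, with $c=0$ in the first case and $c=1$ in the second. In particular $(\Psi,\Phi)\neq0$. Since $\Phi$ is harmonic, $d\Phi=O(|x|^{-3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For smooth $\Psi$, Lemma~\ref{lem:algebra} with $\Theta=d\Psi$ gives
\[
d(\bar\Psi\,dx\wedge d\Psi)=\big(|\D\Psi|^2-|d\Psi|^2\big)\vol\,.
\]
All terms are quadratic in $\Psi$, so they make sense for sections of $E\otimes\H$ and $\tilde E\otimes\H$. The integrated identity extends by density to sections of class $W^{1,2}$, where the boundary term is the pairing of $W^{1/2,2}(M)$ with its dual. For the solution of Lemma~\ref{lem:transmission}, the sphere $|x|=R$ contributes $O(R^{-1})$, and we obtain
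\begin{align*}
\int_\Omega|d\Psi|^2&=-\int_M\Re(\bar\Psi\,df\wedge d\Psi)\,,\\
\int_{\tilde\Omega}|d\Phi|^2&=\int_M\Re(\bar\Phi\,d\tilde f\wedge d\Phi)\,.
\end{align*}
On $M$ we have $\Psi=\sigma\Phi$, and so
\[
\bar\Psi\,df\wedge d\Psi=\kappa|\Phi|^2+\bar\Phi\,d\tilde f\wedge d\Phi\,,
\]
with $\kappa$ as in Lemma~\ref{lem:spin}. Adding the two identities gives
\[
\int_\Omega|d\Psi|^2+\int_{\tilde\Omega}|d\Phi|^2+\int_M\kappa|\Phi|^2=0\,.
\]
Our hypothesis says that $\kappa\ge0$. Hence $\Psi$ and $\Phi$ are parallel. The regions $\Omega$ and $\tilde\Omega$ are connected, so if $\Phi$ had a zero, both sections would vanish identically. Therefore $\sigma=\Psi\Phi^{-1}$ is locally constant.
\end{proof}

In genus zero the data which determine an embedding can be varied freely. Fix the round metric $ds^2$ on $S^2$, and write $H|df|=U_f\,ds$ for a conformal immersion $f:S^2\to\R^3$.

\begin{cor}\label{cor:chart}
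The map $f\mapsto U_f$ induces a bijection from the conformal embeddings $S^2\to\R^3$ with outward Gauss map, modulo orientation preserving similarities, onto an open subset of $C^\infty(S^2)/\R$.
\end{cor}

\begin{proof}
If $U_f-U_{\tilde f}$ is constant, then Theorem~\ref{thm:two} applies to $f$ and $\tilde f$ in one order or the other. This proves injectivity.

To see that the image is open, fix $f$ and put $w=ds/|df|$. The operator $w^{-1}T$ is elliptic, $\H$--linear and self--adjoint for the measure $w\,dA$. Its kernel is $\H$ by Corollary~\ref{cor:vanishing}. So for every smooth real function $\rho$ which is small in $C^1$, the operator $w^{-1}T-\rho$ has an eigenvalue $t$ near $0$ with a smooth eigenfunction $\sigma$ which is $C^1$--close to $1$. Then
\[
\bar\sigma\,df\wedge d\sigma=-(\rho+t)\,w|\sigma|^2dA
\]
is real. Hence $\bar\sigma\,df\,\sigma$ is closed, and equals $d\tilde f$ for an embedding $\tilde f$ which is $C^1$--close to $f$. Lemma~\ref{lem:spin} gives $U_{\tilde f}=U_f+\rho+t$.
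\end{proof}

\section{Spheres and tori}\label{sec:examples}

We finish with three families in which the objects above can be computed. They show that embeddedness cannot be omitted.

\subsection{Dirac spheres}

Let $f$ be the unit sphere and put
\[
\sigma=\mu_1x_1i+\mu_2x_2j+\mu_3x_3k\,,\qquad\mu_1+\mu_2+\mu_3=0\,,\quad\mu_p\in\R\setminus\{0\}\,.
\]
Then $\D\sigma=0$, and $\sigma$ has no zeros on the sphere. The general formula $df\wedge d\sigma=-(N\D\sigma+\partial_N\sigma)\,dA$ gives $df\wedge d\sigma=-\sigma\,dA$. By Lemma~\ref{lem:spin}, the form $\bar\sigma\,df\,\sigma$ integrates to an immersed sphere with $\tilde H|d\tilde f|=2|df|$. These are among the Dirac spheres of \cite{Richter}.

For $\mu=(1,1,-2)$ and $\mu=(1,2,-3)$ the ratio $\max\tilde H/\min\tilde H$ is $4$ and $9$, respectively. So the two spheres have the same half--density but are not similar. By Theorem~\ref{thm:one}, neither is embedded.

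\subsection{Tori of revolution}

Let $(\rho(x),z(x))$ be a closed regular curve with $\rho>0$. The torus
\[
f(x,y)=\rho(x)(i\cos y+j\sin y)+z(x)k
\]
is isothermic, with $\omega=\rho^{-2}(f_x\,dx-f_y\,dy)$. Along a parallel $a$ and a meridian $b$ we find
\[
\int_a\omega=0\,,\qquad\int_af\omega=-2\pi k\,,\qquad\int_b\omega=k\oint\frac{dz}{\rho^2}\,.
\]
If the profile curve is simple and bounds a domain $G$ counterclockwise, then
\[
\E(\omega)=4\pi\int_G\rho^{-3}\,d\rho\,dz>0\,.
\]
For a figure eight profile whose two lobes have the same weighted area, all periods of $\omega$ vanish. Such an immersed torus has a closed Christoffel dual.

\subsection{Homogeneous tori}

Consider the embedded torus
\[
f(x,y)=re^{ix/r}+j\,se^{iy/s}\,,\qquad r^2+s^2=1\,,
\]
in the unit sphere of $\H$, with $\omega=f_x^{-1}dx-f_y^{-1}dy$. Eliminating $\beta$ from \eqref{eq:parallel} gives
\[
\alpha_{xx}-\tfrac ir\alpha_x-\varrho\alpha=0\,,\qquad\alpha_{yy}+\tfrac is\alpha_y+\varrho\alpha=0\,.
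\]
So the holonomies along the two generators have the eigenvalues $-e^{\pm i\pi t_1}$ and $-e^{\pm i\pi t_2}$, where
\[
t_1=\sqrt{1-4r^2\varrho}\,,\qquad t_2=\sqrt{1+4s^2\varrho}\,.
\]
A trivial multiplier requires $t_1$ and $t_2$ to be odd integers. Since $s^2t_1^2+r^2t_2^2=1$, this forces $\varrho=0$, in agreement with Theorem~\ref{thm:closing}.

Now let $r=\frac13$ and $\varrho=\frac94$, so that $t_1=0$ and $t_2=3$. The holonomy in the $y$--direction is the identity, and the one in the $x$--direction has the eigenvalue $-1$. Hence there is a parallel section with multiplier $(-1,1)$, and it has trivial multiplier on a double cover of the torus. Thus Theorem~\ref{thm:closing}(2) extends neither to multipliers $\pm1$ nor to immersed surfaces.

\end{document}
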